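\documentclass[12pt]{amsart}
\usepackage{geometry,amssymb,hyperref}
\numberwithin{equation}{section}

\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Xx}{\mathcal{X}}
\newcommand{\Kk}{\mathbf{K}}
\newcommand{\Pp}{\mathbf{P}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Fr}{\operatorname{Fr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{ques}[thm]{Question}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title[Wall crossing for adjoint foliated structures]{Wall crossing for moduli of algebraically integrable adjoint foliated structures}
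\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish wall crossing for moduli of algebraically integrable adjoint foliated structures of general type, in every dimension and rank. For any family of such foliations, the canonical models of $(1-t)K_X+tK_{\Ff}$ have a modular projective compactification. We show that it changes at only finitely many rational values as $t$ increases to $1$, and we construct the wall-crossing and reduction morphisms. This answers a question of Bejleri and DeVleming. The reduction morphisms come from a monotonicity theorem: the normalized CM line bundle increases with $t$ in the nef order.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec: introduction}

The ground field is $\Cc$, and the parameter $t$ is always rational.

A foliation $\Ff$ on a projective variety $X$ determines the divisors $K^t_X:=(1-t)K_X+tK_{\Ff}$. Suppose that $\Ff$ is algebraically integrable. If the adjoint foliated structure $(X,\Ff,t)$ is klt and $K_X^t$ is big, then it has an ample model by \cite{Cas+25}. Cascini, Liu, Meng, Svaldi and Xie \cite{CLMSX25} proved that, for $X$ klt and $\Ff$ canonical, this model changes only finitely often as $t$ increases to $1$. They were motivated by a question of Bejleri and DeVleming: do the moduli spaces of these structures cross walls in the way that moduli of stable pairs do \cite{Has03,ABIP23,MZ23}? The moduli spaces, the wall-crossing morphisms and the reduction morphisms were all left open in \cite{CLMSX25}. We construct them here.

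We formulate the results birationally, so that no hypothesis on singularities is needed. We say that $(X,\Ff)$ is of \emph{$t$-general type} if, for some $m$, the sections of $mK^t_X$ that stay regular on every birational model define a birational map. The Proj of the ring of such sections is the \emph{$t$-canonical model} $X^t$. When $X$ and $\Ff$ are canonical, the condition says that $K^t_X$ is big, and $X^t$ is its ample model.

A \emph{family of algebraically integrable foliations} $(X,\Ff)\to S$ consists of a projective surjection of varieties $X\to S$ with integral general fibers and a nonzero foliation $\Ff$ induced by a dominant map $X\dashrightarrow Z$ over $S$. For $t>0$, let $\Mm^t$ be the normalization of the stack of stable limits of the $t$-canonical models of its general members. The precise definition is in Section \ref{sec: moduli}. We let $\Mm^0$ be the normalized closure of the locus of their $0$-canonical models in the Koll\'ar--Shepherd-Barron stack of stable varieties.

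\begin{thm}\label{thm: main}
Let $(X,\Ff)\to S$ be a family of algebraically integrable foliations whose general member is of $\tau$-general type, where $\tau\in[0,1)\cap\Qq$. Then, for every $t\in[\tau,1)$, $\Mm^t$ is a proper Deligne--Mumford stack with projective coarse space. Moreover, there are rational numbers
$$\tau=t_1<t_2<\dots<t_\ell=1$$
such that the following hold.
\begin{enumerate}
\item \emph{(Chambers)} The stack $\Mm^t$ and its universal foliated variety do not depend on $t\in(t_i,t_{i+1})$. Denote this stack by $\Mm_i$.
\item \emph{(Wall crossing)} There are morphisms
$$\Mm^{t_i}\xleftarrow{\ \alpha_i\ }\Mm_i\xrightarrow{\ \beta_i\ }\Mm^{t_{i+1}},$$
the second being defined when $t_{i+1}<1$. They send every fiber of the universal family, normal or not, to the ample model of $K^{t_i}$ and of $K^{t_{i+1}}$ respectively. Each $\beta_i$ is an isomorphism.
\item \emph{(Reduction)} For $\tau\le t\le t'<1$ there is a surjective morphism $\rho_{t,t'}\colon\Mm^{t'}\to\Mm^t$ which sends the $t'$-canonical model of a general member to its $t$-canonical model. It is birational if $t>0$, and $\rho_{t,t'}\circ\rho_{t',t''}=\rho_{t,t''}$.
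\end{enumerate}
\end{thm}

Thus the walls do not accumulate at $1$, although $K_{\Ff}$ need not have a good minimal model. When $\tau=0$ we obtain a finite tower of compactifications over the moduli space of stable varieties. The walls of the general member do not account for all walls of the moduli problem (Example \ref{ex: pencils}). As in \cite{ABIP23,MZ23}, we work with normalized closures; those papers show that this is necessary already for pairs.

The reason that $\beta_i$ can be inverted is a positivity statement. Let $n=\dim X-\dim S$. Let $\lambda^t$ be the CM $\Qq$-line bundle of $\Mm^t$, whose degree on a family over a complete curve is $(K^t)^{n+1}$, computed with the relative canonical divisor.

\begin{thm}\label{thm: cm}
In the setting of Theorem \ref{thm: main}, $\lambda^t$ is ample on the coarse space of $\Mm^t$. For $\tau\le t\le t'<1$, the class
$$\frac{\lambda^{t'}}{(1-t')^{n+1}}-\rho_{t,t'}^*\frac{\lambda^{t}}{(1-t)^{n+1}}$$
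is nef.
\end{thm}

The walls can also be chosen in terms of numerical invariants.

\begin{thm}\label{thm: uniform}
Fix $n$, a rational number $\tau\in(0,1)$, and $v,w>0$. Consider the algebraically integrable foliated $n$-folds of $\tau$-general type such that $\vol(K^\tau_{X^\tau})\le v$ and the canonical volume of a general leaf is at most $w$. There are finitely many families as in Theorem \ref{thm: main} whose stacks $\Mm^t$ contain the $t$-canonical models of all these foliations, for all $t\in[\tau,1)$. These models change only at a finite set of values of $t$, depending only on $n,\tau,v,w$.
\end{thm}

The bound on the leaves cannot be omitted (Example \ref{ex: leaves}). Nor is it enough to fix the ambient variety: Example \ref{ex: fixed} gives a negative answer to \cite[Question 1.3(2)(a)]{CLMSX25}.

For a fixed parameter, moduli of foliated surfaces have been studied by Chen \cite{Che21} and by Spicer, Svaldi and Velazquez \cite{SSV25}. Fibered surfaces were compactified by Abramovich and Vistoli \cite{AV00}. Several of our methods are borrowed. Karu \cite{Kar00} used weak semistable reduction to bound stable limits. Minimal models of algebraically integrable foliations, and their relation to stable families, come from \cite{ACSS21,HJLL24}. Odaka and Xu \cite{OX12} deduced inversion of adjunction from log canonical modifications. Projectivity follows the method of Koll\'ar \cite{Kol90}, and for stable varieties the ampleness of the CM line bundle is due to Patakfalvi and Xu \cite{PX17}.

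The main new step is Theorem \ref{thm: families}. It uses convexity in $t$ to transfer local stability and positivity from the minimal model of the foliation, at $t=1$, to every chamber. Algebraic integrability is needed for Theorems \ref{thm: main} and \ref{thm: cm} only to construct that minimal model. We do not treat the two ends of the range of $t$.

\begin{ques}
Keep the setting of Theorem \ref{thm: main}.
\begin{enumerate}
\item When is the nef class $\lim_{t\to1}\lambda^t$ on $\Mm_{\ell-1}$ semi-ample?
\item Is there a moduli space at the value of $t$ where $K^t$ ceases to be big, and does the tower map to it?
\end{enumerate}
\end{ques}

\medskip
\noindent\textit{Structure of the paper.} Section \ref{sec: preliminaries} fixes notation and collects facts on locally stable families. Section \ref{sec: models} constructs all $t$-canonical models over one complete base. Section \ref{sec: moduli} constructs $\Mm^t$ and proves that $\lambda^t$ is ample. Section \ref{sec: wall crossing} contains the wall-crossing morphisms, the proofs of the main theorems, and the examples.

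\section{Preliminaries}\label{sec: preliminaries}

Our terminology follows \cite{KM98,BCHM10} for the minimal model program, \cite{Kol23} for families, and \cite{CLMSX25} for foliations.

\subsection{Notation}

\begin{nota}
When $\Ff$ is induced by $X\dashrightarrow Z$, we take $\Cc(Z)$ to be algebraically closed in $\Cc(X)$. For a prime divisor $P$ over $X$, we put $\epsilon(P)=0$ if $P$ is invariant and $\epsilon(P)=1$ otherwise. The second case occurs exactly when $P$ dominates $Z$. For a finite cover $q$, the divisor $K_{q^{-1}\Ff}-q^*K_{\Ff}$ is the non-invariant part of the ramification divisor \cite[Lemma 3.4]{Dru21}.

We write $\overline D$ for the b-divisor formed by the pullbacks of a $\Qq$-Cartier divisor $D$, and $D\wedge D'$ for the coefficientwise minimum of two divisors.
\end{nota}

\begin{defn}
Let $(X,\Ff)\to S$ be a family with $S$ smooth. All structure morphisms to $S$ are denoted by $f$. After fixing rational sections of $\omega_{X/S}$ and $\omega_{\Ff}$, we have on each normal birational model $Y\to S$ the divisor
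$$K^t_Y:=(1-t)K_{Y/S}+tK_{\Ff_Y}.$$
These divisors form a b-divisor $\Kk^t$. Given projective morphisms $X\to U\to S$, a \emph{$t$-canonical model}$/U$ is a normal birational model $X^t$, projective$/U$, such that $K^t_{X^t}$ is ample$/U$ and
$$\Pp^t:=\overline{K^t_{X^t}}\le\Kk^t.$$
It is the relative Proj of the algebra of sections of $\Kk^t$, so it is unique. By the negativity lemma, $\Pp^t$ is the largest nef$/U$ b-Cartier $\Qq$-b-divisor that is at most $\Kk^t$. Hence $\Pp^t$ is \emph{concave} in $t$.
\end{defn}

\subsection{Locally stable families}

A flat projective morphism $X\to T$ to a reduced scheme, with connected fibers, is \emph{locally stable} if its fibers are slc and $K_{X/T}$ is $\Qq$-Cartier. The definition for pairs is analogous.

\begin{thm}[{\cite[4.7, 4.54, 4.55]{Kol23}}]\label{thm: kollar}
\leavevmode
\begin{enumerate}
\item Local stability and $K_{X/T}$ are compatible with base change. A flat projective morphism to a reduced scheme, with connected slc fibers, is locally stable if all its base changes to discrete valuation rings are. Hence local stability can be checked after a proper surjective base change.
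\item Let $(X,\Delta)$ be a normal pair and $f\colon X\to T$ a contraction to a smooth variety. Then $(X,\Delta)\to T$ is locally stable near a closed point $s$ if and only if $(X,\Delta+f^*\Sigma)$ is lc near $X_s$ for one, or equivalently every, snc divisor $\Sigma$ having $s$ as a stratum. In that case $f$ is flat with demi-normal fibers near $s$.
\end{enumerate}
\end{thm}

Throughout, an snc divisor on the base need only be defined on an open subset.

\begin{lem}\label{lem: composition}
Let $f\colon X\to T$ be locally stable with normal generic fiber, where $T$ is normal and $\Qq$-Gorenstein. Then $X$ is normal. If $(T,\Theta)$ is lc, so is $(X,f^*\Theta)$. If $T$ and the generic fiber are klt (resp. canonical), so is $X$.
\end{lem}
\begin{proof}
Normality follows from Serre's criterion. For the last assertion put $\Theta=0$. Let $(T',\Theta')\to(T,\Theta)$ be a crepant log resolution and $f'\colon X'\to T'$ the base change. Then $K_{X'}+f'^*\Theta'$ is the pullback of $K_X+f^*\Theta$. Discrepancies of divisors dominating $T$ are computed on the generic fiber. If $P$ does not dominate $T$, choose near the generic point of its image in $T'$ an snc divisor $\Sigma\supset\Supp\Theta'$ containing that point. By Theorem \ref{thm: kollar}(2),
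$$a(P,X,f^*\Theta)\ge-1+\mult_Pf'^*(\Sigma-\Theta').$$
In the three cases the right side is $\ge-1$, $>-1$, and $\ge0$ respectively.
\end{proof}

The next lemma is a form of the standard semipositivity theorem (cf. \cite{Fuj18}). We prove it by Viehweg's fiber product trick.

\begin{lem}\label{lem: semipositivity}
Let $f\colon X\to T$ be locally stable with klt generic fiber, where $T$ is smooth and projective. Let $N$ be a nef $\Qq$-divisor such that $D:=K_{X/T}+N$ is nef and big$/T$. Then $D$ is nef, and $f_*\Oo_X(kD)$ is a nef vector bundle for every integer $k\ge2$ such that $kD$ is Cartier.
\end{lem}
\begin{proof}
Let $H$ be very ample on $T$. By the base point free theorem $D$ is semi-ample$/T$, so $D+cf^*H$ is nef for some rational $c\ge0$. By Kawamata--Viehweg vanishing, $\Oo_X(kD)$ has no higher direct images, so $\Ee:=f_*\Oo_X(kD)$ is locally free.

The $p$-fold fiber product $X_p$ is klt by Lemma \ref{lem: composition}. Let $D_p$ and $N_p$ be the sums of the pullbacks of $D$ and $N$. For an integer $l>pc(k-1)$, the divisor
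$$kD_p+f^*(K_T+lH)-K_{X_p}=N_p+(k-1)D_p+lf^*H$$
is nef and big. Thus $\Ee^{\otimes p}(K_T+lH)$ has no higher cohomology. By Castelnuovo--Mumford regularity, it is globally generated for $l>pc(k-1)+\dim T$. Letting $p\to\infty$ shows that the twist $\Ee\langle c(k-1)H\rangle$ is nef.

If $kD$ is free$/T$, it follows that $D+\frac{k-1}{k}cf^*H$ is nef. Iterating, we find that $D$ is nef. We may then take $c=0$ above.
\end{proof}

\section{Canonical models in families}\label{sec: models}

In this section $(X,\Ff)\to S$ is a family of algebraically integrable foliations. After compactifying and resolving, we assume that $X$ is smooth and that $X\to Z\to S$ are morphisms of projective varieties. We fix a factorization $X\to U\to S$, with $U$ projective, of one of two kinds.
\begin{enumerate}
\item[(I)] $U=S$, and there is an integer $m_0$ such that, for a Zariski dense set of $s\in S$, the sections of $m_0\Kk^\tau$ on $(X_s,\Ff_s)$ define a birational map.
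\item[(II)] $X\to U$ is birational and $\tau=0$.
\end{enumerate}
As $\Cc$ is uncountable, the families in Theorem \ref{thm: main} satisfy (I). Case (II) is used for inversion of adjunction. Whenever we replace $S$ by an alteration, we replace the other varieties by the normalized main components of their base changes.

\begin{lem}\label{lem: reduction}
Let $W\to T$ and $W\to Q$ be morphisms of projective varieties, the first with geometrically integral generic fiber. Assume that the components of a general nonempty fiber of $W\to T\times Q$ are of general type. Then there is a smooth projective alteration $T_0\to T$ with the following property. For every projective alteration $T_1\to T_0$ with canonical singularities, the canonical model $W_1$ over $T_1\times Q$ of the main component of $W\times_TT_1$ is locally stable over $T_1$. Moreover, $W_1=W_0\times_{T_0}T_1$.
\end{lem}
\begin{proof}
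By \cite[Theorem 0.3, Lemma 6.1]{AK00}, there is a weakly semistable model $W'\to T_0$ which dominates $W$ and has canonical singularities. It is toroidal and equidimensional with reduced fibers, so it is locally stable by Theorem \ref{thm: kollar}(2). Its canonical model $W_0$ over $T_0\times Q$ exists by \cite{BCHM10}. Discrepancies do not decrease from $W'$ to $W_0$, so $W_0\to T_0$ is also locally stable. The variety $W_0\times_{T_0}T_1$ is canonical by Lemma \ref{lem: composition}, and its canonical divisor is ample over $T_1\times Q$. Hence it is $W_1$.
\end{proof}

\begin{prop}\label{prop: V}
After replacing $S$ by a smooth projective alteration, there is a birational model $V$ of $X$, projective$/U$, with the following properties.
\begin{enumerate}
\item $V$ is $\Qq$-factorial klt and $V\to S$ is locally stable.
\item $\Ff_V$ is canonical, and so is $\Ff_{V_s}$ for general $s\in S$.
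\item $M:=K_{\Ff_V}$ is nef$/U$.
\item In case (I), $M$ is nef, and its Cartier index is bounded in terms of the rank of $\Ff$ and an upper bound for the canonical volume of a general leaf.
\end{enumerate}
\end{prop}
\begin{proof}
\noindent\textbf{Step 1.} We construct $V$. In case (I), $K^\tau_X$ is big over $S$ by generic base change. It restricts to the canonical divisor of a general fiber of $X\to Z$, so this fiber is of general type. In both cases, therefore, Lemma \ref{lem: reduction} applies to $X\to Z$ and $X\to U$. It gives a locally stable family $X_0\to Z_0$.

Choose a finite Galois extension of $\Cc(Z)$ containing $\Cc(Z_0)$, and a normal projective model $Q\to Z_0$ of it on which the Galois group acts. Replace $S$ by the Stein factorization of $Q\to S$. Apply Lemma \ref{lem: reduction} to $Q\to S$ and the identity of $Q$, and replace $S$ by the resulting alteration. We obtain a locally stable family $Z'\to S$ such that $Z'$ is canonical and is an alteration of $Z_0$. The field $\Cc(Z')$ is Galois over the function field of the new $Z$, say with group $\Gamma$. By uniqueness of relative canonical models, $\Gamma$ acts regularly on $Z'$, and then on $V':=X_0\times_{Z_0}Z'$.

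By Lemma \ref{lem: composition}, $V'$ is canonical and $(V',f^*\Sigma)$ is lc for every snc divisor $\Sigma$ on $S$. Let $q\colon V'\to V'/\Gamma$ be the quotient, and write $K_{V'}=q^*(K_{V'/\Gamma}+R)$ with $R\ge0$. By \cite[Proposition 5.20]{KM98}, $(V'/\Gamma,R)$ is klt and $(V'/\Gamma,R+f^*\Sigma)$ is lc. A small $\Qq$-factorialization $V$ of $V'/\Gamma$ satisfies (1).

\medskip
\noindent\textbf{Step 2.} We prove (2). Let $\Ff'$ be the foliation induced by $g\colon V'\to Z'$. As $g$ is flat with reduced fibers, $K_{\Ff'}=K_{V'/Z'}$. Let $P$ be a divisor over $V'$. If $P$ dominates $Z'$, then $a(P,\Ff')\ge0$ because the generic fiber of $g$ is canonical. Otherwise, after a birational base change, which is crepant for $K_{V'/Z'}$, we may assume that $Z'$ is smooth and that $P$ dominates a smooth divisor $\Theta\subset Z'$. Then
$$a(P,\Ff')=a(P,V')+1-\mult_Pg^*\Theta\ge0,$$
since $(V',g^*\Theta)$ is lc. Thus $\Ff'$ is canonical.

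The extension $\Cc(V')/\Cc(V)$ ramifies only along invariant divisorial valuations. Hence $K_{\Ff'}=q^*K_{\Ff_{V'/\Gamma}}$, and $\Ff_V$ is canonical. For general $s$, the same argument applies to $V'_s\to Z'_s$.

\medskip
\noindent\textbf{Step 3.} Let $N$ be the pullback to $X_0$ of a sufficiently ample divisor on the original $U$. In case (I), take $N=0$ instead. Then $K_{X_0/Z_0}+N$ is ample$/Z_0$, hence nef by Lemma \ref{lem: semipositivity}. This proves (3) and the nefness in (4).

The bound on the index is as in \cite{HJLL24}. In case (I), $g$ is a stable family, and the volume of its fibers lies in a fixed finite set by \cite{HM06}. Stable varieties of given dimension and volume form a Deligne--Mumford stack of finite type \cite{HMX18,Kol23}. So $\omega_{V'/Z'}^{[p]}$ is invertible for a bounded $p$, and the fibers of $g$ have automorphism groups of bounded order. The stabilizer of a point $x\in V'$ acts on the fiber of this line bundle at $x$ through the automorphism group of $V'_{g(x)}$. Hence a bounded power of the line bundle descends to $V'/\Gamma$.
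\end{proof}

We keep $V$ and $M$ for the rest of the section, and also write $M$ for its pullbacks. The existence and finiteness in the next proposition are versions of the main results of \cite{Cas+25,CLMSX25}. We give a direct proof, which also yields the comparison with $V$ that we need.

\begin{prop}\label{prop: chambers}
The $t$-canonical model $X^t/U$ exists for every $t\in[\tau,1)$, and
\begin{equation}\label{eq: comparison}
\Pp^t\le\overline{K^t_V}.
\end{equation}
There are rational numbers $\tau=t_1<\dots<t_\ell=1$ with the following properties.
\begin{enumerate}
\item For $t\in(t_i,t_{i+1})$, $X^t$ is a fixed model $(X_i,\Ff_i)$, on which $K_{X_i}$ and $K_{\Ff_i}$ are $\Qq$-Cartier.
\item For $t\in[t_i,t_{i+1}]$ with $t<1$, the map $\phi\colon X_i\dashrightarrow X^t$ is a morphism and $K^t_{X_i}=\phi^*K^t_{X^t}$.
\item $\overline{K_{\Ff_{\ell-1}}}=\overline M$.
\item In case (I), there is a dense open set $S^\circ\subset S$ such that $X^t_s$ is the $t$-canonical model of $(X_s,\Ff_s)$ for all $s\in S^\circ$ and all $t\in[\tau,1)$.
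\end{enumerate}
\end{prop}
\begin{proof}
\noindent\textbf{Step 1.} We pass to a generalized pair. By \cite[Corollary 1.4.3]{BCHM10}, there is a $\Qq$-factorial model $\pi\colon Y\to V$ extracting exactly the divisors with $a(P,V)<0$. Write
$$K_Y+B=\pi^*K_V,\qquad K_{\Ff_Y}=M+E.$$
Then $B,E\ge0$ and $(Y,B)$ is klt. Put $u=t/(1-t)$ and
$$D_t:=\pi^*K^t_V\wedge K^t_Y=(1-t)\bigl(K_{Y/S}+(B\wedge uE)+uM\bigr).$$
We claim that $\overline{D_t}\le\Kk^t$. This is clear along divisors on $Y$. Any other divisor has nonnegative discrepancy for both $V$ and $\Ff_V$, so along it $\overline{D_t}\le\overline{K^t_V}\le\Kk^t$.

A section of $mK^t_Y$ is a section of $mK^t_V$, hence of $mD_t$. Therefore $D_t$, $K^t_Y$ and $\Kk^t$ have the same algebra of sections$/U$. By Proposition \ref{prop: V}(2), the same statements hold on a general fiber over $S$. In case (I), generic base change now shows that $D_\tau$ is big$/U$. In case (II) this is automatic. It follows that $D_t$ is big$/U$ for all $t\in[\tau,1)$.

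\medskip
\noindent\textbf{Step 2.} The divisor $B\wedge uE$ is piecewise linear in $u$ with rational breaks, and is constant for $u\gg0$. Consider a compact rational interval on which it is linear. At both endpoints write $D_t/(1-t)\sim_{\Qq,U}H+C$, with the same ample $H$ and with $C\ge0$. For small $\delta>0$, the divisor $uM+\frac\delta2H$ is ample$/U$, so
$$\frac{1+\delta}{1-t}D_t\sim_{\Qq,U}K_Y+\Delta+\frac\delta2H$$
with $(Y,\Delta+\frac\delta2H)$ klt. By \cite[Corollary 1.1.5]{BCHM10}, the interval is a finite union of closed rational intervals, on each of which one birational contraction $Y\dashrightarrow Y_i$ is a semi-ample model$/U$ of all the $D_t$.

Now let $pM$ be Cartier, and take $u_0>\max\{2p\dim Y,\ \tau/(1-\tau)\}$ beyond the last break. Run an MMP$/U$ with scaling for the divisor corresponding to $u_0$. By the bound on lengths of extremal rays, every step is $M$-trivial, and $pM$ stays Cartier (cf. \cite[Section 4]{BZ16}). The resulting minimal model is therefore a semi-ample model of $D_t$ for all $u\ge u_0$. This gives the last interval, and defines the numbers $t_i$.

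\medskip
\noindent\textbf{Step 3.} Let $X^t$ be the ample model$/U$ of $D_t$. Every component of $K^t_Y-D_t$ is contracted on $X^t$. Indeed, a component that is not contracted lies outside the augmented base locus of $D_t$, and adding a small multiple of it would produce new sections, contrary to Step 1. So $D_t$ pushes forward to $K^t_{X^t}$, and $\overline{K^t_{X^t}}\le\overline{D_t}$. This shows that $X^t$ is the $t$-canonical model and proves \eqref{eq: comparison}.

For $t\in(t_i,t_{i+1})$, the images of the $D_t$ on $Y_i$ are trivial on the same curves$/U$, so they define the same contraction $Y_i\to X_i$. Linearity in $t$ gives (1) and (2). On the last interval $\Pp^t=(1-t)\mathbf D+t\overline M$ for a fixed b-divisor $\mathbf D$, which gives (3). For (4), restrict the inequality $\Pp^t\le\overline{D_t}$ to a general fiber and use Step 1. One open set works for all $t$, since only finitely many models and prime divisors are involved.
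\end{proof}

\begin{thm}\label{thm: families}
In the notation of Proposition \ref{prop: chambers}, the following hold.
\begin{enumerate}
\item Each $X_i$ is klt and locally stable over $S$.
\item Each $X^t$ has rational singularities and is flat over $S$ with demi-normal fibers.
\end{enumerate}
In case (I), we also have:
\begin{enumerate}
\item[(3)] $K^t_{X^t}$ is nef, and $f_*\Oo(mK^t_{X^t})$ is a nef vector bundle for all sufficiently divisible $m$.
\item[(4)] For every subvariety $T\subsetneq S$, the divisor $K_{\Ff_i}$ is pseudo-effective on every irreducible component of $f^{-1}(T)\subset X_i$. It is also pseudo-effective on $X_i$.
\end{enumerate}
\end{thm}
\begin{proof}
Put $\mathbf A_i:=\overline{K_{V/S}}-\overline{K_{X_i/S}}$ and $\mathbf G_i:=\overline{K_{\Ff_i}}-\overline M$. On the $i$-th interval,
$$\overline{K^t_V}-\Pp^t=(1-t)\mathbf A_i-t\mathbf G_i.$$
Along each prime divisor, the left side is a nonnegative convex function of $t\in[\tau,1)$. It tends to $0$ as $t\to1$, by Proposition \ref{prop: chambers}(3). A convex function lies above the extension of each of its linear pieces, so evaluating at $t=1$ gives $\mathbf G_i\ge0$. Hence
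\begin{equation}\label{eq: key}
0\le t\mathbf G_i\le(1-t)\mathbf A_i\qquad\text{for }t\in(t_i,t_{i+1}).
\end{equation}

(1) By \eqref{eq: key}, $a(P,X_i)\ge a(P,V)$ for all $P$. Apply Theorem \ref{thm: kollar}(2).

(2) We may assume that $t=t_i$. If $t=0$, then $\phi\colon X_i\to X^t$ is crepant, and we put $\Delta=0$. If $t>0$, then $-K_{X_i}$ is $\phi$-ample, because $K^t_{X_i}$ is $\phi$-trivial and $K^{t'}_{X_i}$ is $\phi$-ample for $t'\in(t_i,t_{i+1})$. In this case fix $s\in S$ and an snc divisor $\Sigma$ having $s$ as a stratum. Choose a general $\Delta\sim_{\Qq,X^t}-K_{X_i}$ such that $(X_i,\Delta)$ is klt and $(X_i,\Delta+f^*\Sigma)$ is lc. In both cases $(X^t,\phi_*\Delta)$ is klt, and it is locally stable near the given point by Theorem \ref{thm: kollar}(2). This implies (2).

(3) We use descending induction on $i$. The divisor $K^{t_{i+1}}_{X_i}$ is nef: for $i=\ell-1$ this follows from Proposition \ref{prop: chambers}(3), and otherwise from the induction hypothesis. For $t\in[t_i,t_{i+1})$, $K^t_{X_i}$ is a positive multiple of $K_{X_i/S}+cK^{t_{i+1}}_{X_i}$ for some $c\ge0$. Apply Lemma \ref{lem: semipositivity}.

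(4) The last assertion holds because $M$ is nef and $\mathbf G_i\ge0$. Let $W$ be a component of $f^{-1}(T)$. By (1), $W$ dominates $T$ and $f$ is smooth at the generic point of $W$. Let $P$ be the divisor obtained by blowing up this point. Choose an snc divisor $\Sigma$, near the generic point of $T$, having $T$ as a stratum. Then $P$ is an lc place of $(X_i,f^*\Sigma)$. Since $(V,f^*\Sigma)$ is lc, $\mult_P\mathbf A_i=0$. By \eqref{eq: key}, $\mult_P\mathbf G_i=0$.

On a high smooth model, the pullback of $K_{\Ff_i}$ is therefore the sum of $M$ and an effective divisor not containing $P$. So it is pseudo-effective on $P$. As $P$ maps onto $W$, the divisor $K_{\Ff_i}|_W$ is pseudo-effective.
\end{proof}

\section{Moduli of stable adjoint foliated structures}\label{sec: moduli}

Fix the dimension $n$, the rank $r$, and $t\in(0,1)$. Let $m$ be a positive integer such that $a=m(1-t)$ and $b=mt$ are integers. On a wall, $K_X$ and $K_{\Ff}$ need not be $\Qq$-Cartier separately. We therefore record them together in a single homomorphism. Its singularities are measured with logarithmic forms, as in Temkin's K\"ahler seminorm \cite{Tem16}.

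\subsection{Stable triples}

\begin{defn}\label{defn: triple}
A \emph{triple} $(X,L,\sigma)$ over a scheme $T$ consists of a flat projective morphism $X\to T$ with geometrically reduced and connected fibers of pure dimension $n$, a line bundle $L$, and a homomorphism
$$\sigma\colon(\Omega^n_{X/T})^{\otimes a}\otimes(\Omega^r_{X/T})^{\otimes b}\longrightarrow L.$$
Suppose that $T$ is the spectrum of a field or of a discrete valuation ring. A \emph{logarithmic tensor} on a component of $X$ is a rational section of the source of $\sigma$ formed, by wedge and tensor products, from forms $dh/h$ with $h$ a nonzero rational function. For a prime divisor $P$ over that component, put
$$A_\sigma(P):=-\frac1m\min_\omega\ord_P\sigma(\omega).$$
Here $\omega$ runs over the logarithmic tensors, and $L$ is trivialized at the center of $P$.

A triple over a field is \emph{stable} if the following hold.
\begin{enumerate}
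\item $X$ is demi-normal and $L$ is ample.
\item At each generic point, $\sigma$ is nonzero and factors through $\omega_X^{\otimes a}\otimes\omega_{\Ff}^{\otimes b}$ for a foliation $\Ff$ of rank $r$.
\item $A_\sigma(P)\ge0$ for all $P$.
\end{enumerate}
\end{defn}

If $y,z_2,z_3,\dots$ are coordinates at a general point of $P=(y=0)$, it suffices to take the minimum over the tensors formed from $dy/y$ and the $dz_j$. Suppose that $X$ is normal over $\Cc$ and satisfies (2). Then $L=\Oo_X(mK^t_X+mB)$, where $mB$ is the divisor of zeros of $\sigma$, and
$$A_\sigma(P)=a(P,\mathfrak A)+t\epsilon(P)+(1-t),\qquad\mathfrak A:=(X,\Ff,B,t).$$
So stability means that the adjoint foliated structure $\mathfrak A$ is lc and $K_{\mathfrak A}$ is ample.

Replacing $(L,\sigma,m)$ by $(L^k,\sigma^{\otimes k},km)$ does not change $A_\sigma$. A divisor with $A_\sigma<0$ can be spread out and specialized. Hence stability is unaffected by field extension, and a triple over a variety with stable closed fibers has all its fibers stable.

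For the rest of this subsection, $R$ is the local ring of a prime divisor on a normal variety. For a triple over $R$, we write $X_\eta$ and $X_0$ for the generic and special fibers, and call a divisor over $X$ \emph{vertical} if its center lies in $X_0$. At a generic point of $X_0$ the forms $dh/h$ generate $\Omega_{X/R}$. Thus a component $P$ of $X_0$ has $A_\sigma(P)\le0$, with equality exactly when $\sigma$ is surjective at its generic point.

\begin{lem}[Adjunction]\label{lem: adjunction}
Let $(X,L,\sigma)$ be a triple over $R$ with $X_\eta$ normal. If $A_\sigma\ge0$ on all vertical divisors, then the special fiber satisfies Definition \ref{defn: triple}(3).
\end{lem}
\begin{proof}
Let $P_0$ be a divisor over a component $W$ of $X_0$. By repeatedly blowing up its center, we find a log resolution of $(X,X_0)$ on which $P_0$ is a component of the intersection of the strict transform $W'=(x=0)$ with another vertical divisor $(y=0)$. Complete $x,y$ by functions $z_j$ to coordinates at a general point of $P_0$. A uniformizer of $R$ is a unit times $xy^c$. So, as a relative form, $dx/x$ is a combination of $dy/y$ and the $dz_j$ with regular coefficients.

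Let $g_k$ be the values of $\sigma$ on the tensors formed from $dy/y$ and the $dz_j$. Choose $e\ge0$ such that all $y^eg_k$ are regular. If $A_{\sigma|_{X_0}}(P_0)<0$, then every $g_k|_{W'}$ vanishes along $P_0$, that is, $y^eg_k\in(x,y^{e+1})$. Let $P$ be the monomial divisor with $\ord_Px=e+1$ and $\ord_Py=1$. The logarithmic forms along $P$ are generated by $dx/x$, $dy/y$ and the $dz_j$, and $\ord_Pg_k\ge1$ for all $k$. Hence $A_\sigma(P)<0$, a contradiction.
\end{proof}

Each family $X^t\to S$ of Section \ref{sec: models} defines a triple with $L=\Oo(mK^t_{X^t})$, for $m$ sufficiently divisible. Indeed, there is a natural $\sigma$ on the smooth locus of $f$. The complement has codimension at least two by Theorem \ref{thm: families}(2), so $\sigma$ extends.

\begin{lem}\label{lem: stable fibers}
Let $\Theta$ be a prime divisor over $S$. The pullback of $(X^t,L,\sigma)$ to the local ring of $\Theta$ satisfies $A_\sigma\ge0$ on vertical divisors. In case (I), all fibers of $(X^t,L,\sigma)$ are stable, and their foliations are algebraically integrable.
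\end{lem}
\begin{proof}
Let $S'\to S$ be a smooth birational model on which $\Theta$ is a smooth divisor, and let $P$ be a vertical divisor on a smooth model $Y\to S'$ of $X$. Along $P$, the logarithmic relative $n$-forms generate $\Oo(K_{Y/S'}+P-f^*\Theta)$. As $P$ is invariant, the logarithmic $r$-forms generate $\Oo(K_{\Ff_Y})$. By \eqref{eq: comparison} and Proposition \ref{prop: V},
\begin{align*}
A_\sigma(P)&=\mult_P\bigl((1-t)(K_{Y/S'}+P-f^*\Theta)+tK_{\Ff_Y}-\Pp^t\bigr)\\
&\ge(1-t)\bigl(a(P,V\times_SS',f^*\Theta)+1\bigr)+t\,a(P,\Ff_V)\ge0.
\end{align*}

Assume (I). If $S$ is a point there is nothing more to prove. Otherwise take for $\Theta$ the divisor obtained by blowing up a closed point $s$. We find that $\sigma$ is surjective at the generic points of $X^t_s$. There $\Ff$ is a subbundle of $T_{X^t/S}$, so it restricts to a foliation on $X^t_s$. Stability follows from Theorem \ref{thm: families}(2) and Lemma \ref{lem: adjunction}. A general plaque of the restricted foliation is a limit of plaques of algebraic leaves of bounded degree, so it is contained in an algebraic set of dimension $r$.
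\end{proof}

\begin{prop}[Inversion of adjunction]\label{prop: inversion}
Let $(X,L,\sigma)$ be a triple over $R$ with stable special fiber. Assume that its geometric generic fiber is the triple of the $t$-canonical model of an algebraically integrable foliation. Then $A_\sigma\ge0$ on vertical divisors. Moreover, every isomorphism between the generic fibers of two such triples extends over $R$.
\end{prop}
\begin{proof}
\noindent\textbf{Step 1.} Under a finite extension of function fields, the logarithmic forms along a divisor generate those along any divisor above it. So $A_\sigma$ is multiplied by the ramification index, and we may prove the first assertion after an alteration of the base. We may also replace $m$ by a multiple.

The scheme $X$ is normal, since $X_\eta$ is normal and $X_0$ is reduced. Spread $X$ out to a projective variety $U$, apply case (II) of Section \ref{sec: models}, and localize again. We obtain a triple $(X',L',\sigma')$ over $R$ and a birational morphism $\pi\colon X'\to X$, such that $L'$ is $\pi$-ample and $A_{\sigma'}\ge0$ on vertical divisors. As $X_\eta$ is its own $t$-canonical model, $\pi$ is an isomorphism of triples over $\eta$.

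Write $\pi^*L=L'(G)$, where $G$ is a vertical Cartier divisor. In local trivializations $\sigma=h\sigma'$, where $h$ is an equation of $G$. Both homomorphisms are surjective at the generic points of $X_0$, so $G$ is $\pi$-exceptional. Since $-G$ is $\pi$-ample, $G$ is effective and its support is the exceptional locus of $\pi$. It suffices to show that $G=0$.

\medskip
\noindent\textbf{Step 2.} Suppose that $G\neq0$. As $X'_0$ is connected, it has a component $W\not\subset\Supp G$ that meets $G$. This component is birational to a component of $X_0$. Let $P_0$ be a prime divisor on the normalization of $W$ lying over $G$, and let $\xi\in X'$ be the image of its generic point. Take $h$ as above near $\xi$. Choose $z_2,\dots,z_n\in\Oo_{X',\xi}$ giving a transcendence basis of the residue field of $\xi$ over that of $R$. The restrictions of $dh/h,dz_2,\dots,dz_n$ to $W$ generate the logarithmic forms along $P_0$.

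Let $\omega$ be a tensor formed from these relative forms. Near $\xi$, the function $h$ is a unit on $X'_\eta$. At each generic point of $X'_0$, it is a unit times a power of a uniformizer of $R$. Hence $\sigma'(\omega)$ is regular in codimension one near $\xi$, and so it is regular at $\xi$. Consequently the restriction of $\sigma(\omega)=h\sigma'(\omega)$ to $W$ vanishes along $P_0$. This gives $A_{\sigma|_{X_0}}(P_0)<0$, contradicting stability.

\medskip
\noindent\textbf{Step 3.} We now know that $A_\sigma\ge0$ on vertical divisors, with equality on the components of $X_0$. Therefore a section $\gamma\in H^0(X_\eta,L^k)$ extends to $X$ if and only if
$$\ord_P\gamma+kmA_\sigma(P)=\max_\omega\ord_P\bigl(\gamma/\sigma(\omega)^k\bigr)\ge0$$
for all vertical $P$. This condition involves only the generic fiber. So the generic fiber determines the ring $\bigoplus_kH^0(X,L^k)$, hence $(X,L)$, and hence $\sigma$.
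\end{proof}

\subsection{Properness and projectivity}

Assume that we are in case (I). Take $m$ so divisible that $L$ embeds every fiber of $X^t\to S$ as a projectively normal scheme cut out by quadrics. We also require, for all $k\ge1$, that $L^k$ has no higher cohomology on the fibers and that $f_*L^k$ is nef. Put $\Ee:=f_*L$, let $d$ be its rank, and let $\Fr\to S$ be its frame bundle.

Subschemes $Y\subset\mathbb P^{d-1}$ with the given Hilbert polynomial, together with a homomorphism $(\Omega^n_Y)^{\otimes a}\otimes(\Omega^r_Y)^{\otimes b}\to\Oo_Y(1)$, are parametrized by a scheme that is affine and of finite type over the Hilbert scheme \cite[7.7.8]{EGA}. The variety $\Fr$ maps to this scheme $\GL_d$-equivariantly. Let $\overline H$ be the reduced closure of the image, and $H\subset\overline H$ the set of stable points. By Proposition \ref{prop: chambers}(4), $\overline H$ is the closure of the locus of framed $t$-canonical models of general members. In particular, it does not depend on the alteration of $S$.

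\begin{thm}\label{thm: proper}
The set $H$ is open in $\overline H$, the morphism $\Fr\to H$ is proper and surjective, and $[H/\GL_d]$ is a proper Deligne--Mumford stack.
\end{thm}
\begin{proof}
By Lemma \ref{lem: stable fibers}, $\Fr$ maps into $H$. Embed $\Fr$ as a dense open subset of a variety $\overline{\Fr}$ that is proper over $\overline H$. Suppose that a closed point $x\in\overline{\Fr}\setminus\Fr$ maps into $H$. Let $R$ be the local ring of a divisor over $\overline{\Fr}$ with center $x$. Over $R$ we have two triples with the same generic fiber, one pulled back from $\overline H$ and one from the projective variety $S$. Both have stable special fibers, so they agree by Proposition \ref{prop: inversion}. Hence the frame extends, and $\operatorname{Spec}R$ maps into $\Fr$. This is a contradiction.

Thus $H$ is the complement of the image of $\overline{\Fr}\setminus\Fr$, and its preimage is $\Fr$. This proves the first two assertions. The same argument, applied to a relative compactification of $\GL_d\times H\to H\times H$, shows that the action is proper. The stabilizers are then proper and affine, hence finite. So $[H/\GL_d]$ is a separated Deligne--Mumford stack. It is proper because $S$ maps onto it.
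\end{proof}

\begin{defn}
We set $\Mm^t:=[H^\nu/\GL_d]$, where $H^\nu$ is the normalization of $H$. We let $\lambda^t$ be $m^{-n-1}$ times the Deligne pairing of $n+1$ copies of the universal line bundle. We will see after Lemma \ref{lem: zmt} that neither depends on $m$.
\end{defn}

\begin{thm}\label{thm: ample}
The class $\lambda^t$ is ample on the coarse space of $\Mm^t$.
\end{thm}
\begin{proof}
\noindent\textbf{Step 1.} The rule $\gamma_0\otimes\dots\otimes\gamma_j\mapsto\gamma_0^{j+1}\,d(\gamma_1/\gamma_0)\wedge\dots\wedge d(\gamma_j/\gamma_0)$ defines a surjection
\begin{equation}\label{eq: jacobian}
f^*\Ee^{\otimes(j+1)}\longrightarrow\Omega^j_{X^t/S}\otimes L^{j+1}.
\end{equation}
Put $k=a(n+1)+b(r+1)+1$ and $\mathcal Q:=f_*L^k$, and let $q$ be the rank of $\mathcal Q$. By \eqref{eq: jacobian}, $\sigma$ gives a map $\Ee^{\otimes(k-1)}\to\mathcal Q$ from which it can be recovered. Together with multiplication, this gives a surjection
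$$\Ee^{\otimes k}\oplus\Ee^{\otimes(k-1)}\longrightarrow\mathcal Q.$$
In a frame, its kernel determines first the embedded fiber and then $\sigma$. So we have an injective morphism from $H$ to a Grassmannian.

\medskip
\noindent\textbf{Step 2.} The bundle $\mathcal Q$ comes from $\Mm^t$. We show that $\det\mathcal Q$ is ample on the coarse space. It is nef. By the Nakai--Moishezon criterion for algebraic spaces \cite[Theorem 3.11]{Kol90}, it suffices to show that it is big on every smooth projective variety $T\to S$ that is generically finite onto its image in the coarse space.

The frame bundle over $T$ maps generically finitely to the Grassmannian, since the stabilizers are finite. It is open in the bundle $\mathbb P$ of lines in the nef vector bundle $\mathcal W:=\Ee_T^{\oplus d}\oplus\Oo_T$. On $\mathbb P$ we have tautological maps $\Oo^d\to\Ee(1)$ and $\Oo\to\Oo(1)$. They induce
$$\bigl((\Cc^d)^{\otimes k}\oplus(\Cc^d)^{\otimes(k-1)}\bigr)\otimes\Oo\longrightarrow\mathcal Q(k),$$
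whose maximal minors define the map to the Grassmannian. Hence $(\det\mathcal Q)(kq)$ is big on $\mathbb P$. Let $\mathcal A$ be an ample line bundle on $T$. For some $l>0$ we obtain a nonzero homomorphism
$$\operatorname{Sym}^{lkq}\mathcal W\longrightarrow(\det\mathcal Q_T)^l\otimes\mathcal A^{-1}.$$
The source is nef, so the target is pseudo-effective. Thus $\det\mathcal Q_T$ is big.

\medskip
\noindent\textbf{Step 3.} Let $C\to S$ be a smooth projective curve and $F$ the class of a fiber of $X^t_C\to C$. Let $\mathcal Q'\subset\mathcal Q_C$ be the maximal destabilizing subbundle, of slope $\mu\ge0$. As $X^t_C$ is reduced, the map $f^*\mathcal Q'\to L^k$ is nonzero on some irreducible component $W$. The twist $\mathcal Q'\langle-\mu\rangle$ is nef, so $kL-\mu F$ is pseudo-effective on $W$. Since $L$ is nef,
$$\frac{\deg\mathcal Q_C}{q}\le\mu\le\mu\,(L^n\cdot F\cdot W)\le k\,(L^{n+1}\cdot W)\le km^{n+1}(\lambda^t\cdot C).$$
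So $qkm^{n+1}\lambda^t-\det\mathcal Q$ is nef, and $\lambda^t$ is ample.
\end{proof}

When $\tau=0$, the proof of Theorem \ref{thm: families}(2) shows that $X^0\to S$ is a stable family. Thus $S$ maps onto $\Mm^0$. This stack is proper by \cite{Kol23}, and $\lambda^0$ is ample by \cite{PX17}.

\section{Wall crossing}\label{sec: wall crossing}

We remain in case (I), with the numbers $t_i$ of Proposition \ref{prop: chambers}.

\subsection{Wall-crossing morphisms}

\begin{lem}\label{lem: zmt}
Let $t,t'>0$. Let $\rho\colon\Mm^t\to\Mm^{t'}$ be a morphism that is compatible with the maps from $S$ and is induced by a birational morphism of foliated families over $\Mm^t$. Then $\rho$ is birational. If moreover $\rho$ is injective on stabilizers and $\rho^*\lambda^{t'}$ is ample, then $\rho$ is an isomorphism.
\end{lem}
\begin{proof}
Let $s,s'\in S^\circ$. For either parameter, the isomorphisms between the triples over $s$ and $s'$ are exactly the birational maps $X_s\dashrightarrow X_{s'}$ that preserve the foliations. So $\rho$ is bijective on points and on stabilizers over a dense open substack. Hence it is birational. Under the further assumptions it is representable, proper and quasi-finite. As the target is normal, Zariski's main theorem applies.
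\end{proof}

An automorphism of a stable triple is determined by its action on the underlying variety, because $\sigma$ is generically surjective. So Lemma \ref{lem: zmt} applies to $(X,L,\sigma)\mapsto(X,L^k,\sigma^{\otimes k})$, and shows that $(\Mm^t,\lambda^t)$ does not depend on $m$.

\begin{prop}\label{prop: morphisms}
Let $t\in(t_i,t_{i+1})$, and let $t'\in[t_i,t_{i+1}]$ with $t'<1$. On the universal family over $\Mm^t$, the divisor $K^{t'}$ is $\Qq$-Cartier and relatively semi-ample. Its ample model commutes with base change and defines a morphism $\Mm^t\to\Mm^{t'}$ compatible with the maps from $S$.
\end{prop}
\begin{proof}
Let $\Xx\to H^\nu$ be the universal family. Its pullback by the proper surjection $\Fr\to H^\nu$ is $X_i\times_S\Fr$. By Theorems \ref{thm: families}(1) and \ref{thm: kollar}(1), $\Xx\to H^\nu$ is locally stable. In particular, $\Xx$ is normal and $K_{\Xx/H^\nu}$ is $\Qq$-Cartier. The map $\sigma$ identifies $L$ with $\Oo(mK^t_{\Xx})$, because it does so on the generic fiber and is surjective at the generic points of all fibers. Hence $K^{t'}_{\Xx}$ is $\Qq$-Cartier, and over $\Fr$ it agrees with the pullback of $K^{t'}_{X_i}$.

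Both $X_i$ and $X^{t'}$ have rational singularities, so $\phi\colon X_i\to X^{t'}$ satisfies $R\phi_*\Oo_{X_i}=\Oo_{X^{t'}}$. For sufficiently divisible $m'$ and all $k\ge1$, the line bundle $\Oo(km'K^{t'}_{X_i})$ therefore has no higher direct images on $S$. It follows that it has no higher cohomology on any fiber, and that the section ring of $X_{i,s}$ equals that of $X^{t'}_s$.

Every fiber of $\Xx$ is one of the $X_{i,s}$. So $K^{t'}_{\Xx}$ is relatively semi-ample, and the algebra $\bigoplus_kf_*\Oo(km'K^{t'}_{\Xx})$ is locally free, is generated in degree one, and commutes with base change. Its Proj $\Xx'$ is normal and flat over $H^\nu$, and pulls back to $X^{t'}\times_S\Fr$. If $t'>0$, it carries a natural triple, defined as before Lemma \ref{lem: stable fibers}. This triple agrees over $\Fr$ with that of $X^{t'}$, since it does so generically. If $t'=0$, then $\Xx'$ is a stable family.

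The construction is $\GL_d$-equivariant. The resulting morphism from the normal stack $\Mm^t$ dominates the closure defining $\Mm^{t'}$, so it lifts to the normalization.
\end{proof}

\begin{prop}\label{prop: monotone}
Let $t_i\le t\le t'\le t_{i+1}$ with $t'<1$.
\begin{enumerate}
\item The class $(1-t')^{-n-1}\lambda^{t'}-(1-t)^{-n-1}\lambda^t$ is nef on $S$.
\item If $t\in(t_i,t_{i+1})$, then the morphism $\Mm^t\to\Mm^{t'}$ of Proposition \ref{prop: morphisms} is an isomorphism.
\end{enumerate}
\end{prop}
\begin{proof}
On $X_i$, put $D:=K^t_{X_i}/(1-t)$ and $D':=K^{t'}_{X_i}/(1-t')$. Both are nef by Theorem \ref{thm: families}(3), and $D'-D=cK_{\Ff_i}$ with $c\ge0$. Let $C\subset S$ be a curve and $W$ a component of $f^{-1}(C)$. By Theorem \ref{thm: families}(4),
$$(D'^{\,n+1}-D^{n+1})\cdot W=c\sum_{j=0}^nK_{\Ff_i}\cdot D^j\cdot D'^{\,n-j}\cdot W\ge0.$$
Summing over $W$ proves (1).

In (2), the pullback of $\lambda^{t'}$ is ample, by (1) and Theorem \ref{thm: ample}. Let $W$ now be a component of a fiber $X_{i,s}$. Then $D|_W$ is ample, and $K_{\Ff_i}|_W$ is pseudo-effective by Theorem \ref{thm: families}(4). So $D'|_W$ is big. The morphism $X_{i,s}\to X^{t'}_s$ to the ample model of $D'$ therefore contracts no component, and it is an isomorphism on a dense open subset of $X_{i,s}$. An automorphism of $X_{i,s}$ inducing the identity on $X^{t'}_s$ is thus the identity. We conclude by Lemma \ref{lem: zmt}.
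\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorems \ref{thm: main} and \ref{thm: cm}]
Properness, projectivity and the ampleness of $\lambda^t$ were proved in Section \ref{sec: moduli}. If $t\le t'$ lie in the same open interval $(t_i,t_{i+1})$, then $\Mm^t\to\Mm^{t'}$ is an isomorphism by Proposition \ref{prop: monotone}(2). It does not change the universal variety, since $K^{t'}$ is relatively ample. This is Theorem \ref{thm: main}(1). Propositions \ref{prop: morphisms} and \ref{prop: monotone}(2) give Theorem \ref{thm: main}(2).

Define $\rho_{t,t'}$ by composing the morphisms $\alpha_i$ and $\beta_i^{-1}$ met as the parameter decreases from $t'$ to $t$. These morphisms satisfy the composition rule. They commute with the surjections from $S$, and they are birational for $t>0$ by Lemma \ref{lem: zmt}. This proves Theorem \ref{thm: main}(3). Finally, nefness can be tested on $S$. So Theorem \ref{thm: cm} follows by summing Proposition \ref{prop: monotone}(1) over the intervals between $t$ and $t'$.
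\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: uniform}]
Let $(X,\Ff)$ be one of the foliated varieties in question, of rank $r$. Below, ``bounded'' means bounded in terms of $n,\tau,v,w$.

\medskip
\noindent\textbf{Step 1.} Apply Section \ref{sec: models} with $S$ a point. By Proposition \ref{prop: V}(4), $pM$ is Cartier for a bounded $p$. Let $\pi\colon Y\to V$ be a log resolution containing all divisors with $a(P,V)<0$, and let $\Delta$ be its reduced exceptional divisor. Write $K_{\Ff_Y}=M+E$, so that $pE$ is integral. With $u=\tau/(1-\tau)$, put
$$D:=K_Y+(\Delta\wedge uE)+uM.$$
Then $\pi^*K^\tau_V\wedge K^\tau_Y\le(1-\tau)D\le K^\tau_Y$. As in Step 1 of the proof of Proposition \ref{prop: chambers}, these three divisors have the same sections as $\Kk^\tau$.

So $D$ is big, the pair $(Y,\Delta\wedge uE)$ is lc with coefficients in a fixed finite set, and $uM$ is nef of bounded Cartier index. Under these conditions, \cite[Theorem 1.3]{BZ16} says that a bounded multiple of $D$ defines a birational map. Hence, for a bounded $m_0$, the sections of $m_0\Kk^\tau$ map $X$ birationally onto a nondegenerate variety $X'\subset\mathbb P^N$ of degree at most $m_0^nv$. In particular $N$ is bounded. Restricting to a general leaf shows that its image has degree at most $m_0^rw$.

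\medskip
\noindent\textbf{Step 2.} Blow up $Y$ so that it maps to $X'$ and resolves the Gauss map, which sends a point to the projective tangent space of its leaf. Let $H$ and $J$ be the pullbacks of the hyperplane class and the Pl\"ucker class. The Jacobians in \eqref{eq: jacobian} show that $K_Y+(n+1)H$ and $K_{\Ff_Y}+(r+1)H-J$ are linearly equivalent to effective divisors. So is $m_0K^\tau_Y-H$. Hence $cK^\tau_Y-(H+J)$ is pseudo-effective for a bounded $c$, and $(H+J)^n\le c^nv$. Thus the graphs of the Gauss maps form a bounded family.

\medskip
\noindent\textbf{Step 3.} We may fix $r$ and $N$. Let $S$ be an irreducible component of the closure, in the Hilbert scheme, of the set of these graphs. Over a dense open subset of $S$ we get a family of foliated varieties. A dense set of its fibers is covered by algebraic leaves of bounded degree. Such leaves form a constructible subset of the relative Chow variety, so they sweep out a dense subset of the total space. Hence the total foliation is algebraically integrable, and by Step 1 we are in case (I).

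Proposition \ref{prop: chambers} now gives one finite set of walls for all members over a dense open subset of $S$, and the $t$-canonical models of these members lie in $\Mm^t$. We conclude by Noetherian induction.
\end{proof}

Birational boundedness of the underlying foliations, without a bound on the leaves, is treated in \cite{CLSS26}. The second example below shows that it does not suffice to bound the walls.

\subsection{Examples}

\begin{ex}\label{ex: pencils}
Let $X$ be a smooth surface with $K_X$ ample. Consider the foliations defined by the pencils in a sufficiently ample linear system. A general pencil has radial base points, so its $t$-canonical model is $X$ for all $t\in[0,\frac12]$.

Now take a pencil spanned by two general curves having a common ordinary point of multiplicity $\mu\ge3$. For small $t>0$, the corresponding foliation on $X$ is stable, and it is a limit of general members. The blow-up of the $\mu$-fold point gives a divisor with $A_\sigma=2-2\mu t$. So this fiber of the universal family is unstable for $t>1/\mu$, and the moduli problem has a wall in $(0,1/\mu]$.
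\end{ex}

\begin{ex}\label{ex: leaves}
Let $h_1,h_2,h_3$ be general cubic forms on $\mathbb P^2$, and let $\Ff_p$ be induced by $h_1^ph_2^{p+1}/h_3^{2p+1}$, where $p\ge1$. This foliation is lc, and $K^t_{\mathbb P^2}$ has degree $9t-3$. The only divisors with $a(P,\Ff_p)<0$ are the weighted blow-ups with weights $(2p+1,p)$ and $(2p+1,p+1)$ at the base points. They have $a(P,\Ff_p)=-1$, and $a(P,\mathbb P^2)$ equals $3p$ and $3p+1$ respectively. Hence the $t$-canonical model is $\mathbb P^2$ for $\frac13<t\le\frac{3p}{3p+1}$, and it changes at $t=\frac{3p}{3p+1}$. The volume at $\tau=\frac12$ does not depend on $p$, but these walls accumulate at $1$.
\end{ex}

\begin{ex}\label{ex: fixed}
Let $Y$ be the blow-up of $\mathbb P^2$ at nine very general points. Cremona transformations produce conic bundles $Y\to\mathbb P^1$ with fiber classes $eH-\sum m_jE_j$, where $\sum m_j=3e-2$ and $e$ is unbounded. Let $X\to Y$ be the double cover branched along a very general plane octic. Then $X$ is the blow-up at $18$ points of a smooth surface with ample canonical divisor $H$, where we also write $H$ for its pullbacks.

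The octic avoids the nodes of the fibers of each conic bundle and has only simple tangencies with the fibers. So each induced fibration $X\to\mathbb P^1$ has nodal fibers $F$. Its foliation is canonical, and $K^t_X=K_X+2tF$. Let $E$ run over the $18$ exceptional curves, and put $m_E=F\cdot E$. The positive part of $K^t_X$ is
$$H+\sum_E\min\{1,2tm_E\}E+2tF.$$
Thus the ample model contracts exactly the curves $E$ with $2tm_E\le1$, and the first wall is $1/(2\max_jm_j)$. On the fixed surface $X$ of general type, this number can be arbitrarily small. So neither $t_2$ nor the set $\{t_i\}$ in \cite[Question 1.3(2)]{CLMSX25} can be chosen in terms of $X$ alone.
\end{ex}

\begin{thebibliography}{CLMSX25}

\bibitem[AK00]{AK00} D. Abramovich and K. Karu, \emph{Weak semistable reduction in characteristic 0}, Invent. Math. \textbf{139} (2000).

\bibitem[AV00]{AV00} D. Abramovich and A. Vistoli, \emph{Complete moduli for fibered surfaces}, arXiv:math/9804097.

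\bibitem[ACSS21]{ACSS21} F. Ambro, P. Cascini, V. V. Shokurov, and C. Spicer, \emph{Positivity of the moduli part}, arXiv:2111.00423.

\bibitem[ABIP23]{ABIP23} K. Ascher, D. Bejleri, G. Inchiostro, and Z. Patakfalvi, \emph{Wall crossing for moduli of stable log pairs}, Ann. of Math. \textbf{198} (2023).

\bibitem[BCHM10]{BCHM10} C. Birkar, P. Cascini, C. D. Hacon, and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[BZ16]{BZ16} C. Birkar and D.-Q. Zhang, \emph{Effectivity of Iitaka fibrations and pluricanonical systems of polarized pairs}, Publ. Math. IH\'ES \textbf{123} (2016).

\bibitem[Cas+25]{Cas+25} P. Cascini, J. Han, J. Liu, F. Meng, C. Spicer, R. Svaldi, and L. Xie, \emph{On finite generation and boundedness of adjoint foliated structures}, arXiv:2504.10737.

\bibitem[CLMSX25]{CLMSX25} P. Cascini, J. Liu, F. Meng, R. Svaldi, and L. Xie, \emph{Variation of algebraically integrable adjoint foliated structures}, arXiv preprint, October 2025.

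\bibitem[CLSS26]{CLSS26} P. Cascini, J. Liu, C. Spicer, and R. Svaldi, \emph{Birational boundedness of stable families}, preprint, 2026.

\bibitem[Che21]{Che21} Y.-A. Chen, \emph{Log canonical models of foliated surfaces}, arXiv:2103.12669.

\bibitem[Dru21]{Dru21} S. Druel, \emph{Codimension 1 foliations with numerically trivial canonical class on singular spaces}, Duke Math. J. \textbf{170} (2021).

\bibitem[Fuj18]{Fuj18} O. Fujino, \emph{Semipositivity theorems for moduli problems}, Ann. of Math. \textbf{187} (2018).

\bibitem[EGA]{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique III, seconde partie}, Publ. Math. IH\'ES \textbf{17} (1963).

\bibitem[HM06]{HM06} C. D. Hacon and J. McKernan, \emph{Boundedness of pluricanonical maps of varieties of general type}, Invent. Math. \textbf{166} (2006).

\bibitem[HMX18]{HMX18} C. D. Hacon, J. McKernan, and C. Xu, \emph{Boundedness of moduli of varieties of general type}, J. Eur. Math. Soc. \textbf{20} (2018).

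\bibitem[HJLL24]{HJLL24} J. Han, J. Jiao, M. Li, and J. Liu, \emph{Volume of algebraically integrable foliations and locally stable families}, arXiv:2406.16604.

\bibitem[Has03]{Has03} B. Hassett, \emph{Moduli spaces of weighted pointed stable curves}, Adv. Math. \textbf{173} (2003).

\bibitem[Kar00]{Kar00} K. Karu, \emph{Minimal models and boundedness of stable varieties}, J. Algebraic Geom. \textbf{9} (2000).

\bibitem[Kol90]{Kol90} J. Koll\'ar, \emph{Projectivity of complete moduli}, J. Differential Geom. \textbf{32} (1990).

\bibitem[Kol23]{Kol23} J. Koll\'ar, \emph{Families of varieties of general type}, Cambridge University Press, 2023.

\bibitem[KM98]{KM98} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[MZ23]{MZ23} F. Meng and Z. Zhuang, \emph{MMP for locally stable families and wall crossing for moduli of stable pairs}, arXiv:2311.01319.

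\bibitem[OX12]{OX12} Y. Odaka and C. Xu, \emph{Log-canonical models of singular pairs and its applications}, Math. Res. Lett. \textbf{19} (2012).

\bibitem[PX17]{PX17} Z. Patakfalvi and C. Xu, \emph{Ampleness of the CM line bundle on the moduli space of canonically polarized varieties}, Algebr. Geom. \textbf{4} (2017).

\bibitem[SSV25]{SSV25} C. Spicer, R. Svaldi, and S. Velazquez, \emph{On moduli of foliated surfaces}, arXiv:2511.13491.

\bibitem[Tem16]{Tem16} M. Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces}, in Nonarchimedean and tropical geometry, Springer, 2016.

\end{thebibliography}

\end{document}
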